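\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}[pro]{Lemma}
\newtheorem{cor}[pro]{Corollary}
\newtheorem{remark}[pro]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathbb G}
\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Dispersion on stratified Lie groups of arbitrary step}
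\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the wave equation of a sub-Laplacian is dispersive on every stratified Lie group other than the real line. The decay is at least $|t|^{-1/3}$, whatever the step. It is at least $|t|^{-1/2}$, which is optimal, when the step is two or the center is the last layer. We also characterize the stratified groups on which the Schr\"odinger equation disperses. Together with the algebra property of Besov spaces, the resulting Strichartz estimates solve semilinear wave equations on all these groups.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Stratified groups and their center}
Throughout, $\G$ is a stratified (or Carnot) group of step $r$. Thus $\G$ is connected and simply connected, and its Lie algebra is
$$
\cG=V_1\oplus\dots\oplus V_r,\qquad [V_1,V_j]=V_{j+1},\qquad V_r\ne\{0\}=V_{r+1}.
$$
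The dilation $\gamma_\delta$ is the automorphism of $\cG$, or of $\G$, which multiplies $V_j$ by $\delta^j$, and $Q=\sum_j j\dim V_j$ is the homogeneous dimension. We fix a basis $X_1,\dots,X_k$ of $V_1$, viewed as left-invariant vector fields, and we set $L=-\Delta_\G=-\sum_i X_i^2$.

The center $\cZ$ of $\cG$ is the sum of the spaces $\cZ_j=\cZ\cap V_j$. Our results involve the set of \emph{central weights}
$$
W=\{j:\ \cZ_j\neq\{0\}\},
$$
which always contains $r$. One has $W=\{r\}$ for H-type groups, for the Engel group and the other filiform groups, for free nilpotent groups, and for groups of unipotent triangular matrices. One has $1\in W$ exactly when $\R$ is a direct factor of $\G$. Every group of step two satisfies one of these two conditions.

\subsection{Dispersion and traveling waves}
Let $\Delta_j=\psi(2^{-2j}L)$ be the Littlewood-Paley operators (see Section~\ref{s:prelim}), and let $\Psi$ be the convolution kernel of $\Delta_0$. For $a>0$ we define
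$$
D_a(t)=\big\|e^{itL^{a/2}}\Delta_0\big\|_{L^1(\G)\to L^\infty(\G)} .
$$
The wave equation corresponds to $a=1$ and the Schr\"odinger equation to $a=2$. Dispersion means that $D_a(t)$ decays as $|t|\to\infty$. The other frequencies are recovered by dilation:
\begin{equation}\label{scaling}
\big\|e^{itL^{a/2}}\Delta_j\big\|_{L^1\to L^\infty}=2^{jQ}D_a(2^{aj}t).
\end{equation}

Suppose that $a\in W$. For $Z\in\cZ_a$ the operators $L$ and $iZ$ commute, and the self-adjoint operator $H_Z=L^{a/2}+iZ$ is homogeneous of degree $a$. We call \emph{traveling wave} a nonzero $f\in L^2(\G)$ in the kernel of some $H_Z$. This means that $e^{itL^{a/2}}f(x)=f(x\exp tZ)$ for all $t$. Approximate traveling waves are measured by
$$
\Omega_a(\varepsilon)=\sup_{Z\in\cZ_a}\big\|\one_{[-\varepsilon,\varepsilon]}(H_Z)\Psi\big\|_{L^2}^2 .
$$

\subsection{Main results and structure of the paper}
In \cite{GS}, Gallagher and Sire prove algebra properties for Besov spaces on groups of polynomial growth; see \cite{Fe,BPV} for later extensions. Such product laws are one of the two tools used to solve nonlinear wave equations at low regularity. The other one is dispersion, and on the Heisenberg group the two were combined by Bahouri and Gallagher \cite{BG}.

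Dispersion is known on far fewer groups than the product laws. On the Heisenberg group, Bahouri, G\'erard and Xu \cite{BGX} obtained the sharp rate $|t|^{-1/2}$ for the wave equation, and found traveling waves for the Schr\"odinger equation. On an H-type group with a center of dimension $n$, Del Hierro \cite{DH} obtained the rates $|t|^{-n/2}$ and $|t|^{-(n-1)/2}$; other functions of $L$ are treated in \cite{So,ST}. Bahouri, Fermanian Kammerer and Gallagher \cite{BFG} studied the Schr\"odinger equation in step two, under a maximal rank assumption. All these works use the explicit diagonalization of $L$ by Hermite functions, which has no analogue from step three on. For the Engel group, Fourier analysis is developed in \cite{BBGL}, and obstructions to local smoothing and to Strichartz estimates without loss of derivatives are found in \cite{Be}. To our knowledge, direct products aside, no decay rate for $D_a$ was known on any group of step three or more.

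Our first theorem covers all stratified groups except the real line, on which waves do not disperse.

\begin{theo}\label{wave}
Let $\G\neq\R$ be a stratified group. Set $\kappa=\frac12$ if $W=\{r\}$ or $1\in W$, and $\kappa=\frac13$ otherwise. Then for all $j\in\Z$ and $t\in\R$,
$$
\big\|e^{it\sqrt L}\Delta_jf\big\|_{L^\infty}\lesssim 2^{jQ}(1+2^j|t|)^{-\kappa}\|f\|_{L^1}.
$$
For every $r\geq2$ there is a group of step $r$, with $W=\{r\}$, on which $D_1(t)\sim|t|^{-1/2}$ for large $|t|$.
\end{theo}

\begin{remark}
We do not know whether $\frac13$ can always be replaced by $\frac12$. The theorem does not extend to all groups of polynomial growth: on the quotient of the Heisenberg group by a nontrivial discrete central subgroup, $L$ has eigenfunctions in $L^2$.
\end{remark}

For a general exponent $a$, traveling waves are the only obstruction to dispersion.

\begin{theo}\label{general}
Let $\G$ be a stratified group and let $a>0$.

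\smallskip\noindent
{\rm(i)} If $a\notin W$, then $D_a(t)\lesssim(1+|t|)^{-\kappa}$, with $\kappa=\frac12$ if $W=\{r\}$ and $\kappa=\frac13$ otherwise.

\smallskip\noindent
{\rm(ii)} If $a\in W$, then $D_a(t)\to0$ as $|t|\to\infty$ if and only if there is no traveling wave. Moreover, for all $\varepsilon>0$ and $t\ne0$,
\begin{equation}\label{twosided}
D_a(t)\lesssim(\varepsilon|t|)^{-1/3}+\Omega_a(\varepsilon),\qquad
\Omega_a(\varepsilon)\lesssim\varepsilon\int_{|t'|\le1/\varepsilon}D_a(t')\,dt' .
\end{equation}
In particular $D_a$ has polynomial decay if and only if $\Omega_a(\varepsilon)\lesssim\varepsilon^\theta$ for some $\theta>0$.
\end{theo}

\begin{remark}
By {\rm(i)}, the Schr\"odinger equation disperses at least like $|t|^{-1/2}$ on the Engel group and on all free nilpotent groups of step $r\geq3$. In case {\rm(ii)} the answer can be arithmetic. Section~{\rm\ref{s:example}} gives groups $\G_\alpha$ of step two on which the Schr\"odinger equation disperses if and only if $\alpha$ is irrational, and at no polynomial rate if $\alpha$ is a Liouville number.
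\end{remark}

\begin{cor}\label{strichartz}
Let $(a,\kappa)$ be as in Theorem~{\rm\ref{wave}} (with $a=1$) or in Theorem~{\rm\ref{general}(i)}. If
$$
2\le p,q\le\infty,\qquad \frac1p+\frac\kappa q\le\frac\kappa2,\qquad s=Q\Big(\frac12-\frac1q\Big)-\frac ap,
$$
then $\|e^{itL^{a/2}}f\|_{L^p(\R;L^q(\G))}\lesssim\|f\|_{\dot B^s_{2,1}}$. When $q<\infty$ one can replace $\dot B^s_{2,1}$ by $\dot B^s_{2,2}$.
\end{cor}

Finally we combine these estimates with the algebra property. Let $P$ be a real homogeneous polynomial of degree $m\geq2$, write $\partial u=(\partial_tu,X_1u,\dots,X_ku)$, and consider, for real data,
\begin{equation}\label{nlw}
\partial_t^2u-\Delta_\G u=P(\partial u),\qquad (u,\partial_tu)_{|t=0}=(u_0,u_1)\in B^{s+1}_{2,1}\times B^s_{2,1}.
\end{equation}
A solution on a time interval $I$ is required to satisfy $(u,\partial_tu)\in C(I;B^{s+1}_{2,1}\times B^s_{2,1})$ and $\partial u\in L^p(I;L^\infty)$, with $p$ as below. The algebra property alone gives local solutions for $s\geq Q/2$.

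\begin{theo}\label{nonlinear}
Let $\G$ and $\kappa$ be as in Theorem~{\rm\ref{wave}}, and set $p=\max(m-1,2/\kappa)$ and $s=Q/2-1/p$.

\smallskip\noindent
If $m-1<2/\kappa$, then \eqref{nlw} has a unique local solution for all data.

\smallskip\noindent
If $m-1\geq2/\kappa$, in which case $s$ is the exponent given by scaling, then \eqref{nlw} has a unique global solution for small data, and $e^{-it\sqrt L}(\partial_tu+i\sqrt Lu)$ converges in $B^s_{2,1}$ as $t\to\pm\infty$.
\end{theo}

The decay estimates use no information on the spectrum of $L$ in the irreducible representations. We write the kernel of the propagator as a matrix coefficient of the regular representation, and average it over dilations. Away from the center, all such coefficients decay. Near the center the average is an oscillatory integral, whose phase is curved because time and the central variables have different weights.

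Several classical ideas enter here. The decay of matrix coefficients goes back to Howe and Moore \cite{HM}, and Lemma~\ref{l:J} is in the spirit of \cite{CHH}. The use of scaling to obtain decay recalls the vector field method of \cite{Kl}. Lemma~\ref{l:vdc} combines Weyl differencing with a transfer to a free nilpotent group, a device familiar from the theory of singular Radon transforms (see for instance \cite{RiSt}).

Section~\ref{s:prelim} collects the tools we need. Theorem~\ref{wave} is proved in Section~\ref{s:wave} and Theorem~\ref{general} in Section~\ref{s:general}. Section~\ref{s:nonlinear} contains the proofs of Corollary~\ref{strichartz} and Theorem~\ref{nonlinear}.

The notation $A\lesssim B$ stands for $A\le CB$, where $C$ depends only on $\G$, $L$, the exponents and the fixed cutoff functions, and $A\sim B$ stands for $A\lesssim B\lesssim A$. We denote by $\|\cdot\|_\cS$ a continuous seminorm on the Schwartz space $\cS(\G)$, which may change from one occurrence to the next.

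\section{Littlewood-Paley decomposition, Besov spaces and central frequencies}\label{s:prelim}

\subsection{Littlewood-Paley decomposition and Besov spaces}
Fix a smooth function $\psi\geq0$, supported in $[1/4,4]$, with $\sum_{j\in\Z}\psi(2^{-2j}\cdot)=1$ on $(0,\infty)$. Set $\Delta_j=\psi(2^{-2j}L)$. Then $f=\sum_j\Delta_jf$ in $L^2(\G)$, and $\Delta_j=\sum_{|j'-j|\le1}\Delta_{j'}\Delta_j$.

For a bounded function $\phi$ we write $\phi(L)f=f\star\cK(\phi)$. By Hulanicki's theorem \cite{Hu}, $\cK(\phi)\in\cS(\G)$ if $\phi\in\cS(\R)$. The kernel of $\Delta_j$ is $\Psi_j=2^{jQ}\Psi\circ\gamma_{2^j}$. One has $\|\cK(\phi)\|_{L^2}^2=c\int_0^\infty|\phi(\eta^2)|^2\eta^{Q-1}d\eta$ (see \cite{Ch}). Writing $\phi$ as a product of two functions of modulus $|\phi|^{1/2}$, we get
\begin{equation}\label{supkernel}
\|\cK(\phi)\|_{L^\infty}\lesssim\int_0^\infty|\phi(\eta^2)|\,\eta^{Q-1}\,d\eta .
\end{equation}

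For $f\in L^2(\G)$, the norm $\|f\|_{\dot B^s_{2,q}}$ is the $\ell^q(\Z)$ norm of $2^{js}\|\Delta_jf\|_{L^2}$. For $s>0$ we set $\|f\|_{B^s_{2,1}}=\|f\|_{L^2}+\|f\|_{\dot B^s_{2,1}}$; equivalent definitions are given in \cite{FMV}. We use the algebra property in the following form \cite{GS,Fe,BPV}: for $s>0$,
\begin{equation}\label{tame}
\|fg\|_{B^s_{2,1}}\lesssim\|f\|_{L^\infty}\|g\|_{B^s_{2,1}}+\|f\|_{B^s_{2,1}}\|g\|_{L^\infty}.
\end{equation}

\subsection{Central frequencies}
Let $\pi(x)f(y)=f(x^{-1}y)$ be the regular representation on $L^2(\G)$, and set $\pi(X)=\frac d{du}\pi(\exp uX)_{|u=0}$ for $X\in\cG$. A bounded operator on $L^2(\G)$ is called \emph{invariant} if it commutes with $\pi$. A self-adjoint operator is called invariant if its spectral projectors are; this is the case of $L$.

Choose complements $V_j=\cM_j\oplus\cZ_j$, set $\cM=\bigoplus_j\cM_j$, and fix a Euclidean norm on $\cG$ for which all the $\cM_j$ and $\cZ_j$ are orthogonal. Every $x\in\G$ is uniquely written $x=\exp(Y+Z)$ with $Y\in\cM$ and $Z\in\cZ$. The partial Fourier transform
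$$
f^\lambda(Y)=(2\pi)^{-\frac12\dim\cZ}\int_\cZ f(\exp(Y+Z))\,e^{i\lambda(Z)}\,dZ,\qquad\lambda\in\cZ^*,
$$
identifies $L^2(\G)$ with $L^2(\cZ^*;L^2(\cM))$. A function of $\lambda$ will also denote the corresponding multiplication operator. Thus $\pi(\exp Z)=e^{i\lambda(Z)}$ and $iZ=\lambda(Z)$ for $Z\in\cZ$. Bounded functions of $\lambda$ are invariant, and they commute with all invariant operators.

One has $(\pi(x)f)^\lambda=\pi_\lambda(x)f^\lambda$, where $\pi_\lambda$ is a unitary representation of $\G$ on $L^2(\cM)$. Likewise an invariant self-adjoint operator $H$ is a direct integral of self-adjoint operators $H_\lambda$ commuting with $\pi_\lambda$ (apply \cite[Section XIII.16]{RS} to $\arctan H$).

If $f\in\cS(\G)$, the norm $\|f^\lambda\|$ in $L^2(\cM)$ decays rapidly in $\lambda$. Hence for $\zeta\in\cZ\setminus\{0\}$ and $\mu>0$, integrating first in the direction of $\zeta$,
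\begin{equation}\label{slab}
\int_{\cZ^*}\frac{(1+|\lambda|)\,\|f^\lambda\|\,\|g^\lambda\|}{1+|\lambda(\zeta)|^2/\mu^2}\,d\lambda\lesssim\frac\mu{|\zeta|}\,\|f\|_\cS\|g\|_\cS .
\end{equation}

\section{Proof of Theorem \ref{wave}}\label{s:wave}

\subsection{Averaging over dilations}\label{s:average}
We keep $a>0$ arbitrary, in view of Theorem~\ref{general}. The kernel of $e^{itL^{a/2}}\Delta_0$ is $K_t=e^{itL^{a/2}}\Psi$, and $D_a(t)=\|K_t\|_{L^\infty}$. This is bounded, by \eqref{supkernel}.

For $\rho\in[1,2]$ and $x\in\G$ we write $x_\rho=\gamma_{\rho^{1/a}}x$. Let $\tilde\psi\in C_c^\infty((0,\infty))$ be real and equal to $1$ on the supports of all the functions $\psi(\rho^{2/a}\cdot)$, and set $g=\cK(\tilde\psi)$. By homogeneity, $F=K_t\circ\gamma_{\rho^{-1/a}}$ equals $e^{it\rho L^{a/2}}(\Psi\circ\gamma_{\rho^{-1/a}})$. Since $F=F\star g$ and $g(y^{-1})=\overline{g(y)}$, we have
$$
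K_t(x^{-1})=F(x_\rho^{-1})=\langle\pi(x_\rho)F,g\rangle .
$$
Choose $\beta\in C_c^\infty((1,2))$ with integral one, and set $f_\rho=\beta(\rho)\,\Psi\circ\gamma_{\rho^{-1/a}}$. The map $\rho\mapsto f_\rho$ belongs to $C_c^\infty((1,2);\cS(\G))$, and
\begin{equation}\label{average}
K_t(x^{-1})=\int_1^2\big\langle e^{it\rho L^{a/2}}\pi(x_\rho)f_\rho,g\big\rangle\,d\rho .
\end{equation}
The main estimate of the paper bounds integrals of this form.

\begin{pro}\label{key}
Let $W_a=W\setminus\{a\}$. Set $\kappa=\frac12$ if $W_a$ has at most one element, and $\kappa=\frac13$ otherwise. Let $x=\exp(Y+Z)$ with $Y\in\cM$ and $Z\in\bigoplus_{j\in W_a}\cZ_j$, let $H$ be an invariant self-adjoint operator, and let $\tau\geq1$. Then, uniformly in $x$, $H$ and $\tau$,
$$
\Big|\int_1^2\big\langle\one_{|H|\geq\tau}\,e^{i\rho H}\pi(x_\rho)f_\rho,g\big\rangle\,d\rho\Big|\lesssim\tau^{-\kappa}.
$$
\end{pro}

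Let us first deduce the estimate of Theorem~\ref{wave}. If $a\notin W$, the proposition applies to every $x\in\G$. Take $H=tL^{a/2}$. For some $c>0$ we have $\one_{|H|\geq c|t|}\,g=g$, so \eqref{average} yields
\begin{equation}\label{nonresonant}
D_a(t)\lesssim(1+|t|)^{-\kappa}\qquad\text{if }a\notin W .
\end{equation}
With \eqref{scaling}, this settles the case $1\notin W$.

If $1\in W$, an orthogonal change of the basis $(X_i)$ leaves $L$ unchanged and makes $X_1$ central. Then $\G=\R\times\G_0$ and $L=-\partial_{x_1}^2+L_0$, where $\G_0$ is stratified, of homogeneous dimension $Q-1$. The function $K_t(x_1,\cdot)$ is the kernel of $\phi(L_0)$, where
$$
\phi(\eta^2)=\frac1{2\pi}\int_\R e^{i(x_1\xi+t\sqrt{\xi^2+\eta^2})}\,\psi(\xi^2+\eta^2)\,d\xi .
$$
Van der Corput's lemma gives $|\phi(\eta^2)|\lesssim(|t|\eta^2)^{-1/2}\one_{\eta\le2}$. If $Q\geq3$, then \eqref{supkernel} on $\G_0$ gives $D_1(t)\lesssim|t|^{-1/2}$. If $Q=2$, then $\G=\R^2$ and the estimate is classical.

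Proposition~\ref{key} is proved in the next three subsections, and the optimality statement in Section~\ref{s:sharp}.

\subsection{Decay away from the center}
Let $\cF$ be the free Lie algebra on generators $E_1,\dots,E_r$, where $E_j$ has weight $j$, divided by the ideal spanned by the brackets of weight larger than $r$. It is graded, nilpotent and finite-dimensional, and we fix a Euclidean norm on it. Set $E=E_1+\dots+E_r$.

For $Y=\sum_jY_j\in\cM$, with $Y_j\in\cM_j$, let $h_Y:\cF\to\cG$ be the homomorphism which sends $E_j$ to $Y_j$. It preserves weights. The number
$$
R(Y)=1+\|h_Y\|
$$
measures the size of the $Y_j$ and of all their iterated brackets. Note that $R(\gamma_\delta Y)\sim R(Y)$ for $\delta\sim1$.

\begin{pro}\label{p:decay}
If $T$ is a bounded invariant operator, $Y\in\cM$ and $f,g\in\cS(\G)$, then
$$
|\langle T\pi(\exp Y)f,g\rangle|\lesssim R(Y)^{-1/2}\,\|T\|\,\|f\|_\cS\|g\|_\cS .
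$$
\end{pro}

In this subsection we write $x=\exp Y$ and
$$
J=\det\big(\mathrm{Id}+\Ad(x)^*\Ad(x)\big)^{1/2}.
$$
We use an orthonormal basis of $\cG$ made of homogeneous vectors, listed by increasing weight. By the Cauchy-Binet formula, $J^2$ is the sum of the squares of all the minors of $\Ad(x)$, including the empty minor $1$.

\begin{lem}\label{l:J}
Let $\mathcal D$ be the set of products of at most $\dim\cG+1$ operators $\pi(X)$, with $X$ in the basis. Then
$$
|\langle T\pi(x)f,g\rangle|\lesssim J^{-1/2}\,\|g\|_\cS\max_{D\in\mathcal D}\|TDf\|_{L^2}.
$$
\end{lem}

\begin{proof}
Set $\Phi_{f,g}(z)=\langle\pi(z)Tf,g\rangle$. Minkowski's inequality gives $\|\Phi_{f,g}\|_{L^2}\le\|Tf\|_{L^2}\|g\|_{L^1}$. Let $U$ be the image of the unit ball of $\cG$ by the exponential map. A left-invariant derivative of $\Phi_{f,g}(uxv)$ in $v$ falls on $f$, and a right-invariant derivative in $u$ falls on $g$. The Sobolev embedding on $U\times U$ therefore gives
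$$
|\Phi_{f,g}(x)|^2\lesssim\sum_{D,D'\in\mathcal D}\int_{U\times U}|\Phi_{Df,D'g}(uxv)|^2\,du\,dv
=\sum_{D,D'\in\mathcal D}\int_\G|\Phi_{Df,D'g}(z)|^2\,|U_z|\,dz,
$$
where $U_z=\{v\in U:\ zv^{-1}x^{-1}\in U\}$. If $v,v'\in U_z$, then both $vv'^{-1}$ and $xvv'^{-1}x^{-1}$ belong to $U^2$. Hence
$$
|U_z|\le\big|\{X\in\cG:\ |X|^2+|\Ad(x)X|^2\le C\}\big|\lesssim J^{-1},
$$
and the lemma follows.
\end{proof}

The next lemma shows that, modulo the center, brackets of any length are bounded by the first power of $J$. We denote by $p_\cM$ and $p_\cZ$ the projections on $\cM$ and $\cZ$.

\begin{lem}\label{l:chain}
For all $w\in\cF$ one has $|p_\cM h_Y(w)|\lesssim J|w|$.
\end{lem}

\begin{proof}
The matrix $A=\Ad(x)-\mathrm{Id}$ satisfies $A_{ii'}=0$ unless $i>i'$. Call \emph{chain} from $i_0$ to $i_n$ a product $A_{i_0i_1}A_{i_1i_2}\cdots A_{i_{n-1}i_n}$ with $i_0>i_1>\dots>i_n$. The matrix $(A_{i_l,i_{l'+1}})_{0\le l,l'<n}$ is triangular, and its determinant is this chain. So every chain is a minor of $A$. By multilinearity it is a bounded linear combination of minors of $\Ad(x)$, hence it is $O(J)$.

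The $(i,i')$ entry of $\ad Y=\log(\mathrm{Id}+A)$ is a bounded linear combination of chains from $i$ to $i'$. The same is true of $\ad Y_j$, which is obtained from $\ad Y$ by keeping only the entries that raise the weight by $j$. The product of a chain from $i$ to $i'$ and a chain from $i'$ to $i''$ is again a chain. It follows that $\|\ad Y_{j_1}\cdots\ad Y_{j_n}\|\lesssim J$ for all $j_1,\dots,j_n$, and so $\|\ad h_Y(w)\|\lesssim J|w|$. Finally $\|\ad X\|\sim|p_\cM X|$ for $X\in\cG$, because the kernel of $\ad$ is $\cZ$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:decay}]
We may assume that $\|T\|=1$. Lemma~\ref{l:J} gives the estimate with $J$ in place of $R(Y)$. It remains to take the central parts of the brackets into account.

Let $w$ belong to a fixed basis of $\cF$ made of homogeneous elements, and set
$$
w'=(e^{\ad E}-\mathrm{Id})w,\qquad X=p_\cM h_Y(w),\qquad X'=p_\cM h_Y(w'),\qquad\zeta=p_\cZ h_Y(w').
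$$
By Lemma~\ref{l:chain}, $|X|+|X'|\lesssim J$. Since $\Ad(x)$ fixes $\cZ$, we have $\Ad(x)X-X=h_Y(w')=X'+\zeta$. Therefore
$$
i\lambda(\zeta)\,\pi(x)=\pi(x)\pi(X)-\pi(X+X')\pi(x).
$$
With $T'=T(1+i\lambda(\zeta)/J)^{-1}$, this gives
$$
\langle T\pi(x)f,g\rangle=\langle T'\pi(x)f,g\rangle+\big\langle T'\pi(x)\pi(\tfrac XJ)f,g\big\rangle+\big\langle T'\pi(x)f,\pi(\tfrac{X+X'}J)g\big\rangle .
$$
If $\zeta\ne0$, then \eqref{slab} shows that $\|T'f'\|_{L^2}\lesssim(J/|\zeta|)^{1/2}\|f'\|_\cS$ for every $f'\in\cS(\G)$. Lemma~\ref{l:J}, applied to $T'$, then bounds each of the three terms by $C|\zeta|^{-1/2}\|f\|_\cS\|g\|_\cS$. We have proved that
$$
|\langle T\pi(x)f,g\rangle|\lesssim\big(J+\max_w|h_Y(w')|\big)^{-1/2}\|f\|_\cS\|g\|_\cS .
$$

Let $\cF'$ be the span of the homogeneous components of the elements $w'$, and let $\cF^1=\cF$, $\cF^{n+1}=[\cF,\cF^n]$. If $w\in\cF^n$ has weight $l$, the component of weight $l+j$ of $(e^{\ad E}-\mathrm{Id})w$ equals $[E_j,w]$ modulo $\cF^{n+2}$. Hence $\cF^{n+1}\subset\cF'+\cF^{n+2}$ for all $n\geq1$, so that $\cF'$ and the $E_j$ span $\cF$. Since $h_Y$ preserves weights and $|Y_j|\lesssim J$, we get $R(Y)\lesssim J+\max_w|h_Y(w')|$. This proves the proposition.
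\end{proof}

\subsection{A van der Corput lemma for unitary representations}
Let $\F$ be the simply connected group of $\cF$, identified with $\cF$ by the exponential map. Its group law is polynomial, of degree at most $r$. Set $d=\dim\cF$ and
$$
\Gamma(\rho)=\sum_{j=1}^r\rho^{j/a}E_j\in\F,\qquad\rho\in[1,2].
$$
Fix $\omega\in\cS(\cF)$ with integral one, whose Euclidean Fourier transform is supported in the unit ball, and let $\omega_\Lambda(z)=\Lambda^d\omega(\Lambda z)$.

Let $\sigma$ be a unitary representation of $\F$, and let $H$ be a self-adjoint operator such that $e^{i\rho H}$ commutes with $\sigma$ for all $\rho$. Given a real phase $\varphi$ and an amplitude $b$, we consider
$$
\cA(b)=\int b(\rho)\,e^{i\varphi(\rho)}e^{i\rho H}\sigma(\Gamma(\rho))\,\sigma(\omega_\Lambda)\,d\rho,\qquad\text{where}\quad\sigma(\omega_\Lambda)=\int_\F\omega_\Lambda(z)\sigma(z)\,dz .
$$
The constants below do not depend on $\sigma$, $H$, $\Lambda$ or $\mu$.

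\begin{lem}\label{l:vdc}
There is $c_0\in(0,1)$, depending only on $r$ and $a$, with the following property. Let $I\subset[1,2]$ be an interval, let $b\in C_c^\infty(I)$, and assume that on $I$
$$
|\varphi''|\geq\mu,\qquad|\varphi^{(l+2)}|\le C_l\,\mu|I|^{-l},\qquad|b^{(l)}|\le C_l|I|^{-l}\qquad(l\geq0).
$$
If $1\le\Lambda\le c_0\mu$, then $\|\cA(b)\|\le C\mu^{-1/2}$, where $C$ depends only on $r$, $a$ and the $C_l$.
\end{lem}

\begin{proof}
We have $\cA(b)^*\cA(b)=\sigma(\omega_\Lambda)^*\int e^{iuH}\cA_u\,du$, where
$$
\cA_u=\int b_u(\rho)\,e^{i\varphi_u(\rho)}\sigma(\Gamma_u(\rho))\,\sigma(\omega_\Lambda)\,d\rho
$$
and
$$
b_u(\rho)=b(\rho+u)\overline{b(\rho)},\qquad\varphi_u(\rho)=\varphi(\rho+u)-\varphi(\rho),\qquad\Gamma_u(\rho)=\Gamma(\rho)^{-1}\Gamma(\rho+u).
$$
Note that $H$ does not appear in $\cA_u$. Set $M=\mu|u||I|$. It is enough to prove that
\begin{equation}\label{Au}
\|\cA_u\|\lesssim|I|(1+M)^{-2},
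\end{equation}
since the integral in $u$ of the right-hand side is $2/\mu$. This is obvious if $M\le1$ or if $I_u=I\cap(I-u)$ is empty. So we may assume that $1\le M\le\mu$ and fix $\rho_0\in I_u$.

Set $v(\rho)=\Gamma_u(\rho)^{-1}\Gamma_u(\rho_0)$ for $\rho\in I_u$. This is a smooth function of $(\rho,\rho_0,u)$, which vanishes when $u=0$ and when $\rho=\rho_0$. Thus
\begin{equation}\label{v}
|v(\rho)|\lesssim|u||I|,\qquad|v^{(l)}(\rho)|\lesssim|u|\quad(l\geq1).
\end{equation}
Since $\Gamma_u(\rho)=\Gamma_u(\rho_0)v(\rho)^{-1}$, we have $\cA_u=\sigma(\Gamma_u(\rho_0))\int_\F G(z)\sigma(z)\,dz$, with
$$
G(z)=\int b_u(\rho)\,e^{i\varphi_u(\rho)}\,\omega_\Lambda(v(\rho)z)\,d\rho .
$$
Hence $\|\cA_u\|\le\|G\|_{L^1(\F)}$.

Let $\eta=\Lambda^{-1}(c_0M)^{1/r}$, and let $\mathcal O$ be the set of those $z$ such that $|v(\rho)z|<\eta$ for some $\rho\in I_u$. The rapid decay of $\omega$ gives
$$
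\int_{\F\setminus\mathcal O}|G|\lesssim|I|\int_{|z|\geq\eta}|\omega_\Lambda(z)|\,dz\lesssim|I|M^{-2}.
$$
A point of $\mathcal O$ is of the form $z=v(\rho')^{-1}z'$ with $|z'|<\eta$. From $M\le\mu$ and $1\le\Lambda\le c_0\mu$ we get $(1+\eta)^r\le2^rc_0\mu/\Lambda$. As the group law has degree at most $r$, \eqref{v} implies for such $z$ that
$$
\Lambda|z|\lesssim\Lambda\eta+\Lambda|u||I|(1+\eta)^r\lesssim M,\qquad
\Lambda\,|\partial_\rho^l(v(\rho)z)|\lesssim\Lambda|u|(1+\eta)^r\lesssim c_0\mu|u|\quad(l\geq1),
$$
with constants depending only on $r$, $a$ and $l$. In particular $|\mathcal O|\lesssim(M/\Lambda)^d$.

By Fourier inversion, $\Lambda^{-d}G(z)$ is a superposition, over $|\xi|\le1$, of oscillatory integrals with amplitude $b_u$ and phase
$$
\Phi(\rho)=\varphi_u(\rho)+\Lambda\,\xi\cdot(v(\rho)z).
$$
We have $|\varphi_u'|\geq\mu|u|$ on $I_u$. So if $c_0$ is small enough and $z\in\mathcal O$, then $|\Phi'|\geq\mu|u|/2$ and $|\Phi^{(l+1)}|\lesssim\mu|u||I|^{-l}$. Each integration by parts gains a factor $M^{-1}$, whence $|G(z)|\lesssim\Lambda^d|I|M^{-d-2}$ on $\mathcal O$. Therefore $\int_{\mathcal O}|G|\lesssim|I|M^{-2}$, and \eqref{Au} is proved.
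\end{proof}

We now allow the second derivative of the phase to vanish.

\begin{lem}\label{l:poly}
Fix $b\in C_c^\infty((1,2))$. Let $\varphi(\rho)=\sum_{j=1}^r\alpha_j\rho^{j/a}$ with $\alpha_j\in\R$, and let $1\le\Lambda\le c_0\mu$. Then, uniformly in the $\alpha_j$,
$$
\|\cA(b)\|\lesssim\mu^{-1/2}+\big|\{\rho\in[1,2]:\ |\varphi''(\rho)|\le C_*\mu\}\big|,
$$
where $C_*$ depends only on $r$ and $a$.
\end{lem}

\begin{proof}
The trivial bound $\|\cA(b)\|\lesssim\|b\|_{L^1}$ settles the case $\varphi''\equiv0$. Otherwise
$$
\varphi''(\rho)=\alpha\,\rho^{-2}\prod_i(\rho^{1/a}-z_i),
$$
with $\alpha\ne0$ and at most $r$ complex numbers $z_i$, one of which is $0$. The function $\ell(\rho)=\min_i|\rho^{1/a}-z_i|$ is bounded and Lipschitz on $[1,2]$, uniformly in $\varphi$. Take a Whitney covering of $\{\ell>0\}$ by intervals $I\subset[1,2]$, with bounded overlap and with $\ell\sim|I|$ on $I$. Let $(\chi_I)$ be an associated partition of unity, with $|\chi_I^{(l)}|\lesssim|I|^{-l}$.

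On $I$, each factor $\rho^{1/a}-z_i$ has modulus at least $c|I|$ and bounded derivatives. Setting $\mu_I=\inf_I|\varphi''|$, we infer that $|\varphi^{(l+2)}|\lesssim\mu_I|I|^{-l}$ on $I$ for all $l\geq0$. The intervals with $\mu_I<\mu$ are thus contained in $\{|\varphi''|\le C_*\mu\}$, and we use the trivial bound for them. For the others, Lemma~\ref{l:vdc} gives $\|\cA(b\chi_I)\|\lesssim\mu_I^{-1/2}$. It remains to check that
\begin{equation}\label{geometric}
\sum_{\mu_I\geq\mu}\mu_I^{-1/2}\lesssim\mu^{-1/2}.
\end{equation}

Attach to each $I$ a point $\rho_I\in I$ and an index $i$ such that $\ell(\rho_I)=|\rho_I^{1/a}-z_i|$. The triangle inequality gives $|\rho_I^{1/a}-z_{i'}|\sim\ell(\rho_I)+|z_i-z_{i'}|$ for every $i'$. Hence
$$
\mu_I\sim P_i(|I|),\qquad\text{where}\quad P_i(y)=|\alpha|\prod_{i'}\big(y+|z_i-z_{i'}|\big).
$$
For given $i$ and $n$, the intervals of length about $2^{-n}$ attached to $i$ lie within $O(2^{-n})$ of each other, so their number is bounded. As $P_i(2y)\geq2P_i(y)$, the sum in \eqref{geometric} is dominated by a bounded number of geometric series, and \eqref{geometric} follows.
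\end{proof}

\subsection{Proof of Proposition \ref{key}}
Let $R=R(Y)$, and let $\sigma(z)=\pi(\exp h_Y(z))$, which is a unitary representation of $\F$. Since $h_Y(\Gamma(\rho))=\gamma_{\rho^{1/a}}Y$, we have
$$
\pi(x_\rho)=e^{i\varphi_\lambda(\rho)}\sigma(\Gamma(\rho)),\qquad\varphi_\lambda(\rho)=\sum_{j\in W_a}\rho^{j/a}\lambda(Z_j),
$$
where $Z_j$ is the component of $Z$ in $\cZ_j$. By Proposition~\ref{p:decay}, for $T$ invariant and $f\in\cS(\G)$,
\begin{equation}\label{decayrho}
|\langle T\sigma(\Gamma(\rho))f,g\rangle|\lesssim R^{-1/2}\|T\|\,\|f\|_\cS .
\end{equation}
Set
$$
\mu=c_1\tau^{2\kappa},\qquad\Lambda=c_0\mu,
$$
where $c_1\in(0,1)$ is a constant chosen in Step 3. If $R\geq\Lambda$, the result follows from \eqref{decayrho}. So we assume that $1\le R\le\Lambda\le\tau$. Let
$$
\cE=\Big\{\lambda\in\cZ^*:\ \max_{[1,2]}\big(|\varphi_\lambda'|+|\varphi_\lambda''|\big)\geq\tau/2\Big\},
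$$
and insert $\one_{\cE^c}(\lambda)+\one_\cE(\lambda)$ in the integral to be estimated.

\smallskip\noindent
\emph{Step 1: the non-stationary frequencies.} By the joint functional calculus of $H$ and $\lambda$, we define the invariant operators
$$
U(\rho)=e^{i(\rho H+\varphi_\lambda(\rho))},\qquad S(\rho)=\frac{\one_{\cE^c}(\lambda)\,\one_{|H|\geq\tau}}{i(H+\varphi_\lambda'(\rho))}\,\cdotp
$$
Then $\|S\|+\|S'\|\lesssim\tau^{-1}$, and $\one_{\cE^c}\one_{|H|\geq\tau}U=(SU)'-S'U$ in the strong sense. On $\cS(\G)$ we have $\partial_\rho\,\sigma(\Gamma(\rho))=\sigma(\Gamma(\rho))\pi(\xi_\rho)$, where $\xi_\rho$ is the image by $h_Y$ of the logarithmic derivative of $\Gamma$. In particular $|\xi_\rho|\lesssim R$. After an integration by parts, the contribution of $\cE^c$ is
$$
-\int_1^2\Big\langle S'U\sigma(\Gamma)f_\rho+SU\sigma(\Gamma)\big(\pi(\xi_\rho)f_\rho+\partial_\rho f_\rho\big),\,g\Big\rangle\,d\rho .
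$$
By \eqref{decayrho} it is $O(R^{1/2}/\tau)$, hence $O(\tau^{-1/2})$.

\smallskip\noindent
\emph{Step 2: regularization.} For $f\in\cS(\G)$, writing $X_z=h_Y(z)/\Lambda$,
$$
\sigma(\omega_\Lambda)f-f=\int_\cF\omega(z)\int_0^1\pi(\exp uX_z)\,\pi(X_z)f\,du\,dz .
$$
Here $|X_z|\le(R/\Lambda)|z|\le|z|$, and translations act on $\cS(\G)$ with polynomial growth. Hence $\|\sigma(\omega_\Lambda)f-f\|_\cS\lesssim(R/\Lambda)\|f\|_\cS$. By \eqref{decayrho}, replacing $f_\rho$ by $\sigma(\omega_\Lambda)f_\rho$ in the contribution of $\cE$ produces an error $O(R^{1/2}/\Lambda)$. This is $O(\Lambda^{-1/2})=O(\tau^{-\kappa})$.

\smallskip\noindent
\emph{Step 3: the remaining frequencies.} We expand $f_\rho$ in a Fourier series:
$$
f_\rho=b(\rho)\sum_{n\in\Z}e^{2\pi in\rho}f_{(n)},\qquad b\in C_c^\infty((1,2)),\qquad\sum_n\|f_{(n)}\|_\cS<\infty .
$$
Let $f$ be one of the $f_{(n)}$, and let $\sigma_\lambda(z)=\pi_\lambda(\exp h_Y(z))$. The corresponding term is
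$$
\int_\cE\Big\langle\int b(\rho)\,e^{i\varphi_\lambda(\rho)}e^{i\rho(H_\lambda+2\pi n)}\sigma_\lambda(\Gamma(\rho))\,\sigma_\lambda(\omega_\Lambda)f^\lambda\,d\rho,\ \one_{|H_\lambda|\geq\tau}\,g^\lambda\Big\rangle\,d\lambda .
$$
By Lemma~\ref{l:poly}, applied for each $\lambda$, it is bounded by a constant times
\begin{equation}\label{last}
\mu^{-1/2}\|f\|_{L^2}+\int_1^2\int_\cE\one_{|\varphi_\lambda''(\rho)|\le C_*\mu}\,\|f^\lambda\|\,\|g^\lambda\|\,d\lambda\,d\rho .
\end{equation}
The first term is $O(\tau^{-\kappa}\|f\|_\cS)$. For the second one we may assume that $Z\neq0$, since otherwise $\cE$ is empty. We have
$$
\varphi_\lambda''(\rho)=\lambda(\zeta_\rho),\qquad\zeta_\rho=\sum_{j\in W_a}\frac ja\Big(\frac ja-1\Big)\rho^{j/a-2}Z_j ,
$$
and none of the coefficients vanishes, because $a\notin W_a$.

If $W_a$ has one element, then $|\varphi''_\lambda(\rho)|\sim|\lambda(Z)|\gtrsim\tau$ for all $\lambda\in\cE$ and all $\rho$. As $\mu=c_1\tau$, the second term of \eqref{last} vanishes if $c_1$ is small enough.

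If $W_a$ has several elements, we use that $|\zeta_\rho|\sim|Z|$ and $\one_\cE(\lambda)\lesssim|\lambda||Z|/\tau$. By \eqref{slab}, the second term of \eqref{last} is at most a constant times
$$
\frac{|Z|}\tau\,\frac\mu{|Z|}\,\|f\|_\cS\le\tau^{-1/3}\|f\|_\cS .
$$
Summing over $n$ completes the proof of Proposition~\ref{key}.\qed

\subsection{Optimality}\label{s:sharp}
Let $r\geq2$, and let $\cN=\cN_1\oplus\dots\oplus\cN_{r-1}$ be the free nilpotent Lie algebra of step $r-1$ on two generators. Its center is $\cN_{r-1}$. Let $\mathsf D$ be the derivation which multiplies $\cN_j$ by $j$. We define $\cG=\cN\oplus\cN^*\oplus\R Z$, where $\cN^*\oplus\R Z$ is an abelian ideal, $Z$ is central, and
$$
[X,\vartheta]=-\vartheta\circ\ad X+\vartheta(\mathsf DX)Z,\qquad X\in\cN,\quad\vartheta\in\cN^* .
$$
This formula is the restriction to $\cN$ of the coadjoint action of $\cN\rtimes\R\mathsf D$, so $\cG$ is a Lie algebra. It is graded if $\cN_j^*$ is given weight $r-j$ and $Z$ weight $r$.

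For $1\le j\le r-2$, an element of $\cN_j$ annihilated by $[\cN_1,\cN_{j+1}^*]$ is central in $\cN$, hence zero. So $[\cN_1,\cN_{j+1}^*]=\cN_j^*$. Since also $[\cN_1,\cN_1^*]=\R Z$, the algebra $\cG$ is stratified of step $r$. As $\mathsf D$ is invertible, the $Z$-component of the bracket is a nondegenerate form on $\cN\oplus\cN^*$. In particular $\cZ=\R Z$ and $W=\{r\}$.

By the theorem of Moore and Wolf \cite{MW}, this nondegeneracy implies that for each $\lambda\ne0$ there is a unique irreducible unitary representation $u_\lambda$ with $u_\lambda(\exp zZ)=e^{i\lambda z}$, and that the Plancherel measure is $c|\lambda|^{\dim\cN}d\lambda$. The inversion formula gives, for $\phi\in\cS(\R)$,
$$
\cK(\phi)(\exp zZ)=c\int_\R e^{i\lambda z}\tr\phi(u_\lambda(L))\,|\lambda|^{\dim\cN}\,d\lambda .
$$
The operators $\phi(u_1(L))$ are of trace class, because $\cK(\phi)\in\cS(\G)$. So $u_1(L)$ has discrete spectrum $e_0<e_1<\cdots$. Moreover $e_0>0$, since a null vector would be fixed by $\G$. By dilation, the eigenvalues of $u_\lambda(L)$ for $\lambda>0$ are the $e_i\lambda^{2/r}$.

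As $\psi$ has compact support, there is an open interval of $\lambda>0$ on which $\psi(e_i\lambda^{2/r})\ne0$ for $i=0$ and for no other $i$. Let $\chi\geq0$ be a nonzero test function on this interval. Convolving $z\mapsto K_t(\exp zZ)$ with a suitable fixed Schwartz function, we obtain
$$
D_a(t)\gtrsim\sup_{z\in\R}\Big|\int e^{i(z\lambda+te_0^{a/2}\lambda^{a/r})}\chi(\lambda)\,d\lambda\Big| .
$$
If $a\ne r$, the stationary phase theorem shows that the right-hand side is at least $c|t|^{-1/2}$ for large $|t|$. Taking $a=1$ ends the proof of Theorem~\ref{wave}.\qed

\section{Proof of Theorem \ref{general}}\label{s:general}

Statement (i) is \eqref{nonresonant}, and Section~\ref{s:sharp} shows that the exponent $\frac12$ cannot be improved there. From now on $a\in W$.

\subsection{The criterion}
We start with \eqref{twosided}. In the first inequality we may assume that $\tau=\varepsilon|t|\geq1$. Write $x=x'\exp(tZ)$, where $Z\in\cZ_a$ and $x'$ is as in Proposition~\ref{key}. Then \eqref{average} becomes
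$$
K_t(x^{-1})=\int_1^2\big\langle e^{i\rho tH_Z}\pi(x'_\rho)f_\rho,g\big\rangle\,d\rho .
$$
Let $\Pi=\one_{|H_Z|<\varepsilon}$. Proposition~\ref{key}, with $H=tH_Z$, gives
$$
|K_t(x^{-1})|\lesssim\tau^{-1/3}+\sup_\rho\|\Pi f_\rho\|_{L^2}\|\Pi g\|_{L^2}.
$$
Both $f_\rho$ and $g$ are of the form $\phi(L)\sum_{|j|\le j_0}\Psi_j$, with $\phi$ bounded and $j_0$ fixed. Since $H_Z$ is homogeneous, $\|\Pi\Psi_j\|_{L^2}^2\le2^{jQ}\Omega_a(2^{-aj}\varepsilon)$. This proves the first inequality, after $\varepsilon$ is multiplied by a constant.

For the second one, note that $|\langle e^{itH_Z}\Psi,\Psi\rangle|=|\langle\pi(\exp tZ)K_t,\Psi\rangle|\lesssim D_a(t)$. We integrate against $\varepsilon(1-\varepsilon|t|)_+$, whose Fourier transform is nonnegative, and larger than $\frac12$ on $[-\varepsilon,\varepsilon]$. This gives the result.

By \eqref{twosided}, $D_a(t)\to0$ if and only if $\Omega_a(\varepsilon)\to0$ as $\varepsilon\to0$. Suppose that there is a traveling wave, so that the projector $\Pi_0$ on the kernel of some $H_Z$ is nonzero. It is invariant and commutes with dilations. If $\Pi_0\Psi=0$, then $\Pi_0\Delta_jf=f\star\Pi_0\Psi_j=0$ for all $j$ and all $f\in\cS(\G)$, which forces $\Pi_0=0$. Hence $\Omega_a(\varepsilon)\geq\|\Pi_0\Psi\|_{L^2}^2>0$ for all $\varepsilon$.

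Conversely, suppose that $\Omega_a(\varepsilon)$ does not tend to zero. Let $\nu$ be the joint spectral measure of $(L^{a/2},\lambda)$ for the vector $\Psi$. It is a finite measure on $[0,2^a]\times\cZ^*$. There are $c>0$ and $Z_n\in\cZ_a$ such that the sets
$$
A_n=\{(y,\lambda):\ |y+\lambda(Z_n)|\le1/n\}
$$
satisfy $\nu(A_n)\geq c$. By \eqref{slab}, $\nu(A_n)\lesssim1/|Z_n|$. So $(Z_n)$ is bounded, and a subsequence converges to some $Z$. Along this subsequence, $\limsup A_n$ is contained in $\{y+\lambda(Z)=0\}$, which therefore has measure at least $c$. Thus $H_Z$ has a nontrivial kernel, and Theorem~\ref{general} is proved.\qed

\subsection{An example}\label{s:example}
Let $\alpha>0$. For $\lambda=(\lambda_0,\lambda_1,\lambda_2)\in\R^3$, consider the matrices
$$
S(\lambda)=\begin{pmatrix}\lambda_1&\lambda_2\\ \lambda_2&-\lambda_1\end{pmatrix},\qquad M(\lambda)=S(\lambda)\oplus\big(\lambda_0\,\mathrm{Id}+\alpha S(\lambda)\big).
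$$
Let $\G_\alpha$ be the group of step two with $V_1=\C^4$, $V_2=\R^3$ and $\lambda([v,w])=\operatorname{Im}\langle M(\lambda)v,w\rangle$, and let $L$ be defined by an orthonormal basis of $V_1$. Set $\varrho=(\lambda_1^2+\lambda_2^2)^{1/2}$. By the diagonalization of $L$ in step two (see \cite{BFG}), for $a=2$ the measure $\nu$ is carried by the graphs of the functions
$$
e_n(\lambda)=(n_1+n_2)\varrho+n_3|\lambda_0+\alpha\varrho|+n_4|\lambda_0-\alpha\varrho|,\qquad n_i\ \text{odd and positive},
$$
and each graph carries the measure $c\,\psi(e_n(\lambda))^2|\det M(\lambda)|\,d\lambda$. So there is a traveling wave if and only if some $e_n$ agrees with a linear form on a set of positive measure.

Away from $|\lambda_0|=\alpha\varrho$, the function $e_n$ is locally a combination of $\lambda_0$ and $\varrho$, where $\varrho$ has the coefficient $n_1+n_2+\alpha(\pm n_3\pm n_4)$. If $\alpha$ is irrational this is never zero, so $D_2(t)\to0$.

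On the other hand, for positive integers $p,q$ and $n=(1,2p-1,1,2q+1)$,
$$
e_n(\lambda)=(2q+2)\lambda_0+2(p-\alpha q)\varrho\qquad\text{on }\{\lambda_0>\alpha\varrho\}.
$$
If $\alpha=p/q$, this gives a traveling wave. If $|\alpha-p/q|$ is small, the region where $\lambda_0>2\alpha\varrho$ and $\varrho\sim\lambda_0\sim1/q$ shows that $\Omega_2(C|\alpha-p/q|)\gtrsim q^{-7}$. When $\alpha$ is a Liouville number, this rules out any bound $\Omega_2(\varepsilon)\lesssim\varepsilon^\theta$, and hence any polynomial decay of $D_2$.

\section{Strichartz estimates and semilinear wave equations}\label{s:nonlinear}

\subsection{Proof of Corollary \ref{strichartz}}
The operators $U(t)=e^{itL^{a/2}}\Delta_0$ are uniformly bounded on $L^2$, and $\|U(t)U(t')^*\|_{L^1\to L^\infty}\lesssim(1+|t-t'|)^{-\kappa}$. Under these two assumptions, and since $\kappa<1$, the theorem of Keel and Tao \cite[Theorem 1.2]{KT} gives $\|U(t)f\|_{L^pL^q}\lesssim\|f\|_{L^2}$ for all $(p,q)$ in the stated range. By dilation, and because $\Delta_j=\sum_{|j'-j|\le1}\Delta_{j'}\Delta_j$,
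\begin{equation}\label{strichartzj}
\|e^{itL^{a/2}}\Delta_jf\|_{L^p(\R;L^q)}\lesssim2^{js}\|\Delta_jf\|_{L^2}.
\end{equation}
We then sum over $j$. When $q<\infty$ we use the Littlewood-Paley inequality $\|f\|_{L^q}^2\lesssim\sum_j\|\Delta_jf\|_{L^q}^2$, a consequence of the multiplier theorem of \cite{Ch}, and Minkowski's inequality.\qed

\subsection{Proof of Theorem \ref{nonlinear}}
Write $B=B^s_{2,1}$, and note that $s>0$. We take $v=\partial_tu+i\sqrt Lu$ as the unknown. Then $\partial u=\cR v$, where
$$
\cR v=\big(\operatorname{Re}v,\ X_1L^{-1/2}\operatorname{Im}v,\ \dots,\ X_kL^{-1/2}\operatorname{Im}v\big),
$$
and \eqref{nlw} is equivalent to
\begin{equation}\label{duhamel}
v(t)=e^{it\sqrt L}v_0+\int_0^te^{i(t-t')\sqrt L}P(\cR v(t'))\,dt',\qquad v_0=u_1+i\sqrt Lu_0\in B .
\end{equation}
One recovers $u$ as $u_0+\int_0^t\operatorname{Re}v$.

For every integer $N\geq0$, the operator $2^{-2Nj}L^NX_iL^{-1/2}\Delta_j$ is the convolution with a dilate of a fixed Schwartz function, normalized in $L^1$. Taking $N=0$ shows that $\|\cR\Delta_jv\|_{L^\infty}\lesssim\|\Delta_jv\|_{L^\infty}$. In general we get
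$$
\|\Delta_{j'}\cR\Delta_jv\|_{L^2}\lesssim\min\big(1,2^{2N(j-j')}\big)\|\Delta_jv\|_{L^2}.
$$
Since $s>0$ and $\cR$ is bounded on $L^2$, it follows that $\cR$ is bounded on $B$.

For $0<T\le\infty$, consider the continuous functions $v:(-T,T)\to B$ with finite norm
$$
\|v\|_T=\|v\|_{L^\infty((-T,T);B)}+\|\cR v\|_{L^p((-T,T);L^\infty)} .
$$
As $p\geq2/\kappa$, we can use \eqref{strichartzj} with $q=\infty$, and we get $\|e^{it\sqrt L}v_0\|_T\lesssim\|v_0\|_B$. By Minkowski's inequality, the integral term in \eqref{duhamel} has norm at most $C\|P(\cR v)\|_{L^1((-T,T);B)}$. Iterating \eqref{tame} gives
\begin{equation}\label{multi}
\|f_1\cdots f_m\|_B\lesssim\sum_i\|f_i\|_B\prod_{l\ne i}\|f_l\|_{L^\infty}.
\end{equation}
By H\"older's inequality in time, we deduce that
$$
\|P(\cR v)-P(\cR\tilde v)\|_{L^1((-T,T);B)}\lesssim T^{1-\frac{m-1}p}\big(\|v\|_T+\|\tilde v\|_T\big)^{m-1}\|v-\tilde v\|_T ,
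$$
where the power of $T$ is absent if $p=m-1$.

The right-hand side of \eqref{duhamel} is therefore a contraction on a ball of radius $C\|v_0\|_B$ in two situations: when $m-1<p$ and $T$ is small, and when $m-1=p$, $T=\infty$ and $\|v_0\|_B$ is small. In the second one $P(\cR v)\in L^1(\R;B)$, so $e^{-it\sqrt L}v(t)$ converges in $B$ as $t\to\pm\infty$.

Uniqueness follows from the same estimates on short time intervals. When $m-1=p$, we have $m\geq3$, so each term given by \eqref{multi} for the difference contains a norm of $\cR v$ or $\cR\tilde v$ in $L^pL^\infty$, and this norm is small on a short interval. Theorem~\ref{nonlinear} is proved.\qed

\begin{thebibliography}{99}

\bibitem{BBGL} H. Bahouri, D. Barilari, I. Gallagher and M. L\'eautaud, Spectral summability for the quartic oscillator with applications to the Engel group, \emph{J. Spectr. Theory} 13 (2023).

\bibitem{BFG} H. Bahouri, C. Fermanian Kammerer and I. Gallagher, Dispersive estimates for the Schr\"odinger operator on step-2 stratified Lie groups, \emph{Anal. PDE} 9 (2016), 545--574.

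\bibitem{BG} H. Bahouri and I. Gallagher, Paraproduit sur le groupe de Heisenberg et applications, \emph{Rev. Mat. Iberoamericana} 17 (2001), 69--105.

\bibitem{BGX} H. Bahouri, P. G\'erard and C.-J. Xu, Espaces de Besov et estimations de Strichartz g\'en\'eralis\'ees sur le groupe de Heisenberg, \emph{J. Anal. Math.} 82 (2000), 93--118.

\bibitem{Be} L. Benedetto, Quantum-classical correspondence and obstruction to dispersion on the Engel group, arXiv:2408.16407.

\bibitem{BPV} T. Bruno, M. M. Peloso and M. Vallarino, Besov and Triebel-Lizorkin spaces on Lie groups, \emph{Math. Ann.} 377 (2020), 335--377.

\bibitem{Ch} M. Christ, $L^p$ bounds for spectral multipliers on nilpotent groups, \emph{Trans. Amer. Math. Soc.} 328 (1991), 73--81.

\bibitem{CHH} M. Cowling, U. Haagerup and R. Howe, Almost $L^2$ matrix coefficients, \emph{J. Reine Angew. Math.} 387 (1988), 97--110.

\bibitem{DH} M. Del Hierro, Dispersive and Strichartz estimates on H-type groups, \emph{Studia Math.} 169 (2005), 1--20.

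\bibitem{Fe} J. Feneuil, Algebra properties for Besov spaces on unimodular Lie groups, \emph{Colloq. Math.} 154 (2018), 205--240.

\bibitem{FMV} G. Furioli, C. Melzi and A. Veneruso, Littlewood-Paley decompositions and Besov spaces on Lie groups of polynomial growth, \emph{Math. Nachr.} 279 (2006), 1028--1040.

\bibitem{GS} I. Gallagher and Y. Sire, Besov algebras on Lie groups of polynomial growth, \emph{Studia Math.} 212 (2012), 119--139.

\bibitem{HM} R. Howe and C. C. Moore, Asymptotic properties of unitary representations, \emph{J. Funct. Anal.} 32 (1979), 72--96.

\bibitem{Hu} A. Hulanicki, A functional calculus for Rockland operators on nilpotent Lie groups, \emph{Studia Math.} 78 (1984), 253--266.

\bibitem{KT} M. Keel and T. Tao, Endpoint Strichartz estimates, \emph{Amer. J. Math.} 120 (1998), 955--980.

\bibitem{Kl} S. Klainerman, Uniform decay estimates and the Lorentz invariance of the classical wave equation, \emph{Comm. Pure Appl. Math.} 38 (1985), 321--332.

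\bibitem{MW} C. C. Moore and J. A. Wolf, Square integrable representations of nilpotent groups, \emph{Trans. Amer. Math. Soc.} 185 (1973), 445--462.

\bibitem{RS} M. Reed and B. Simon, \emph{Methods of modern mathematical physics IV: Analysis of operators}, Academic Press, 1978.

\bibitem{RiSt} F. Ricci and E. M. Stein, Harmonic analysis on nilpotent groups and singular integrals II: Singular kernels supported on submanifolds, \emph{J. Funct. Anal.} 78 (1988), 56--84.

\bibitem{So} M. Song, Decay estimates for fractional wave equations on H-type groups, \emph{J. Inequal. Appl.} 2016, Paper No. 246.

\bibitem{ST} M. Song and J. Tan, Decay estimates and Strichartz inequalities for a class of dispersive equations on H-type groups, \emph{Discrete Contin. Dyn. Syst.} 50 (2026), 103--131.

\end{thebibliography}

\end{document}
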